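\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\def\re{{\mathbb R}}
\def\la{\lambda}
\def\cR{{\mathcal R}}
\def\cE{{\mathcal E}}
\def\cT{{\mathcal T}}
\def\cP{{\mathcal P}}
\def\fr{{\mathfrak r}}
\def\Rea{\operatorname{Re}}
\def\Op{\operatorname{Op}}

\begin{document}
\title[Frame flows in nonpositive curvature]{Ergodicity of frame flows on
nonpositively curved three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented $3$-manifold of nonpositive sectional curvature.
We prove that its frame flow is ergodic, and in fact Bernoulli, exactly when
$M$ has rank one. This extends the three-dimensional case of a theorem of Brin
and Gromov, and it applies to graph manifolds. We show that a Pestov identity
holds for eigenfunctions of the flow that are only square integrable. The one
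term of this identity which has no sign is an integral of winding numbers, and
we prove that it vanishes.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented Riemannian $3$-manifold of class
$C^\infty$, and let $FM$ be its bundle of positive orthonormal frames
$(e_1,e_2,e_3)$. The {\it frame flow} $\Phi$ moves a frame by parallel transport
along the geodesic tangent to $e_1$. It is an $SO(2)$-extension of the geodesic
flow $\phi$ on the unit sphere bundle $SM$. It preserves the measure built from
the volume of $M$ and the Haar measure of $SO(3)$, and all ergodic properties
below refer to this measure.

In this paper the sectional curvature of $M$ is {\it nonpositive}. A unit
vector has {\it rank one} if its geodesic carries no nonzero parallel normal
Jacobi field. Such vectors form an open invariant set, and $M$ has rank one if
this set is nonempty. By the work of Ya.~Pesin, W.~Ballmann and M.~Brin, and
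K.~Burns \cite{P,BB,Bu}, the restriction of $\phi$ to this set is Bernoulli.

For strictly negative curvature, M.~Brin and M.~Gromov \cite{BG} proved that the
frame flow is ergodic in every odd dimension other than $7$. In the remaining
dimensions ergodicity is known under pinching conditions \cite{BK,BP,CLMS}. The
argument of \cite{BG} is topological. In dimension three, a failure of
ergodicity produces a continuous nowhere zero section of a power of the tangent
bundle of the sphere $S_xM$, which is impossible.

The continuity of that section comes from hyperbolicity, and in nonpositive
curvature one can expect it only at vectors of rank one. This is not enough. In
the graph manifolds of Gromov \cite{Gr} every sphere $S_xM$ contains vectors of
higher rank, and over each product piece there really are invariant sections,
singular in the direction of the circle factor. For a general smooth metric the
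vectors of higher rank may form a much more complicated set. We show that the
theorem of Brin and Gromov nevertheless holds with no assumption on this set.

\medskip

\noindent{\bf Theorem A.} {\it Let $M$ be a closed connected oriented
$3$-manifold of nonpositive sectional curvature. The following are equivalent:
\begin{enumerate}
\item $M$ has rank one;
\item the frame flow is ergodic;
\item the frame flow is Bernoulli.
\end{enumerate}}

\medskip

Many $3$-manifolds carry metrics of rank one but none of negative curvature
\cite{Gr,L}. Ergodicity of the frame flow is also the hypothesis under which
D.~Jakobson and A.~Strohmaier \cite{JS} prove quantum ergodicity for the Dirac
operator. Theorem A comes from the following statement about the generator $H_1$
of $\Phi$.

\medskip

\noindent{\bf Theorem B.} {\it Suppose in addition that $M$ has rank one. If
$W\in L^2(FM)$ and $H_1W=i\la W$ for some $\la\in\re$, then $W$ is constant.}

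\medskip

Let us deduce Theorem A. If $M$ has rank one, Theorem B says that $\Phi$ is
weakly mixing. Its factor $\phi$ is then ergodic on all of $SM$, so the vectors
of rank one have full measure and $\phi$ is Bernoulli. D.~Rudolph \cite{R} proved
that a weakly mixing isometric extension of a Bernoulli transformation is
Bernoulli. Applied to the time one maps, this gives (3), which implies (2). If
$M$ has higher rank, its universal cover splits off a line by rank rigidity
\cite{Ba,BS}. Then $M$ is flat or has a parallel line field, and in both cases
$\phi$ has a nonconstant first integral.

Our main tool is the identity of L.~Pestov \cite{PS}, in the form for vector
bundles found in \cite{GPSU}, together with its localization to Fourier modes
\cite{GK,PSU}. M.~Ceki\'c, T.~Lefeuvre, A.~Moroianu and U.~Semmelmann \cite{CLMS}
introduced this identity into the study of frame flows. In their setting the
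invariant sections are smooth. Ours are only in $L^2$, and the next theorem is
what allows us to use the identity. In it $E$ is a Hermitian bundle over $M$
with a unitary connection and $\pi:SM\to M$ is the projection. The operators $X$
and $\nabla$ are the covariant derivatives on $\pi^*E$ along the geodesic flow
and along all horizontal directions. Unlabelled norms are $L^2$ norms.

\medskip

\noindent{\bf Theorem C.} {\it Let $M$ be closed and nonpositively curved, and
let $w$ be an $L^2$ section of $\pi^*E$ with $Xw=i\la w$, $\la\in\re$. Then there
are smooth sections $w^L$, $L\ge1$, such that as $L\to\infty$
\[
\|w^L-w\|\to0,\qquad \|(X-i\la)w^L\|\,(1+\|\nabla w^L\|)\to0 .
\]}

The proof of Theorem C uses a bounded truncation of a positive commutator, a
device familiar from the virial theorems of spectral theory \cite{GG}. Energy
identities for the Fourier modes of a measurable first integral also appear in
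recent work of OpenAI on triangular billiards, from which we use no result.

Once Pestov's identity is available, a single curvature term stands in the way
of Theorem B. This term vanishes provided that certain winding numbers, taken
along the circles of latitude in $S_xM$, do not jump. We rule out jumps by
studying the high Fourier modes of the eigenfunction.

\section{Preliminaries}

Define the symmetric endomorphism $\cR$ of $TM$ by
\[
R(a,b)c=\cR(a\times b)\times c,
\]
where $R$ is the curvature tensor. The plane with unit normal $n$ has curvature
$-\langle\cR n,n\rangle$, so $\cR\ge0$.

Fix an integer $s\ge0$ and let $E=(TM\otimes\mathbb C)^{\otimes s}$. For a section
$u(x,v)\in E_x$ of $\pi^*E$ and $a\in T_xM$, we write $\nabla_au$ for the covariant
derivative in the direction $a$ with $v$ parallel. Thus $X=\nabla_v$, and we put
$\nabla^\perp u=\nabla u-v\otimes Xu$. Let $S_a$ be the derivation of $E_x$ induced
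by $b\mapsto a\times b$, and set
\[
V_au=-d_vu\,(a\times v),\qquad T_a=V_a+S_a .
\]
The operators $T_a$ generate the action $(g\cdot u)(v)=g\,u(g^{-1}v)$ of the
rotations of $T_xM$. Hence the Ricci identity reads
\begin{equation}\label{ricci}
\nabla^2_{a,b}u-\nabla^2_{b,a}u=T_{\cR(a\times b)}u .
\end{equation}
We regard $\nabla u$, $Vu$, $Su$ and $Tu$ as sections of $\pi^*(TM\otimes E)$ and
define
\begin{gather*}
\cE(u)=\|\nabla u\|^2+\|\cR^{1/2}Tu\|^2,\qquad
\cT(u)=\Rea\langle\cR Tu,Su\rangle,\\
\cP(u)=\|\nabla^\perp u\|^2+\|\cR^{1/2}Tu\|^2-\cT(u).
\end{gather*}
We have $\cT=0$ when $s=0$, and in general
\begin{equation}\label{twist}
|\cT(u)|\le C\|\cR^{1/2}Tu\|\,\|u\| .
\end{equation}
Throughout, $c$ and $C$ denote positive constants that may change from line to
line.

Let $\Delta\ge0$ be the Laplacian of the spheres $S_xM$. We expand
$u=\sum_{k\ge0}u_k$ with $\Delta u_k=k(k+1)u_k$. Each $u_k$ is a section of a bundle
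of finite rank over $M$. The operators $\nabla$, $V$ and $S$ commute with $\Delta$,
so $\cE(u)=\sum\cE(u_k)$. It follows that smooth sections are dense among those
of finite energy, for the norm $(\cE(u)+\|u\|^2)^{1/2}$.

We have $X=X_++X_-$, where $X_\pm$ changes $k$ by $\pm1$ and $X_+^*=-X_-$. Clearly
$\|X_\pm u\|\le\|\nabla u\|$. Let ${\mathcal H}_k$ be the space of spherical harmonics
of degree $k$. On
$\re^3\otimes{\mathcal H}_k={\mathcal H}_{k+1}\oplus{\mathcal H}_k\oplus{\mathcal H}_{k-1}$,
contraction with $v$ multiplies squared norms by $\frac{k+1}{2k+3}$, $0$ and
$\frac{k}{2k-1}$ respectively. Therefore $\|\nabla u_0\|^2=3\|X_+u_0\|^2$, and for
$k\ge1$
\begin{equation}\label{grad}
\|\nabla u_k\|^2\ge\frac{2k+3}{k+1}\|X_+u_k\|^2+\frac{2k-1}{k}\|X_-u_k\|^2 .
\end{equation}

A covector $\xi\in T_v^*SM$ determines the number $\sigma=\xi(X)$ and a normal
Jacobi field $Y$ along the geodesic of $v$. Here $Y(0)$ is the vertical part of
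$\xi$, and $-Y'(0)$ is its horizontal part orthogonal to $v$. The lift of $\phi$
to $T^*SM$ preserves $\sigma$ and shifts the parameter of $Y$.

Let $H_i$ be the horizontal vector field on $FM$ that projects to $e_i$. These
fields preserve the measure. If $M$ has rank one, its holonomy group is $SO(3)$.
Otherwise the restricted holonomy group would fix a vector, the universal cover
would split off a line, and every geodesic would lie in a flat plane.

\begin{Lemma}\label{access}
Suppose that $M$ has rank one.
\begin{enumerate}
\item A function $f\in L^2(SM)$ with mean value $\bar f$ satisfies
$\|f-\bar f\|\le C\|\nabla f\|$.
\item If $W\in L^2(FM)$ and $H_iW=c_iW$ for constants $c_1,c_2,c_3$, then $W$ is
smooth.
\end{enumerate}
\end{Lemma}

\begin{proof}
Any two frames are joined by a horizontal path. Fix $z_0\in FM$. By the orbit
theorem \cite{Su}, for each $z\in FM$ there are a composition
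$\Psi_t=e^{t_1H_{i_1}}\cdots e^{t_rH_{i_r}}$ and $t^0\in\re^r$ such that
$\Psi_{t^0}(z)=z_0$ and $t\mapsto\Psi_t(z)$ is a submersion at $t^0$.

Lift $f$ to $FM$. Then $\|f\circ\Psi_t-f\|\le\sum|t_i|\,\|\nabla f\|$. Squaring and
integrating over $t$ near $t^0$, we find neighbourhoods $U$ of $z$ and $U_0$ of
$z_0$, independent of $f$, with
\[
\int_U\int_{U_0}|f(z')-f(z'')|^2\,dz''\,dz'\le C\|\nabla f\|^2 .
\]
Finitely many of the sets $U$ cover $FM$, and (1) follows. For (2), we have
$W=\exp(-\sum t_jc_{i_j})\,W\circ\Psi_t$. Integrating against a bump function of $t$
supported near $t^0$ expresses $W$ near $z$ by an integral with a smooth kernel.
\end{proof}

\section{Proof of Theorem B}

In this section $M$ has rank one and $P=X-i\la$. We use Theorem C, which is
proved independently in Section 4. We start with the form of the identity of
\cite{GPSU} that we need.

\begin{Lemma}[Pestov's identity]\label{pestov}
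The operator $[\Delta,X]$ is symmetric, and every smooth section $u$ satisfies
\[
\cP(u)=\Rea\langle Xu,[\Delta,X]u\rangle=\Rea\langle Pu,[\Delta,X]u\rangle .
\]
\end{Lemma}

\begin{proof}
In an orthonormal basis $b_i$ of $T_xM$ we have $X=\sum v_i\nabla_i$. Let
$\partial_i$ be the components of the gradient on the sphere and put
$B_i=v_i-\partial_i$. Then $B_i$ is skew-symmetric, $[\Delta,v_i]=2B_i$, and
$[B_i,v_j]=v_iv_j-\delta_{ij}$. So $[\Delta,X]=2\sum B_i\nabla_i$ is symmetric, which
gives the second equality. By (\ref{ricci}),
\begin{align*}
\tfrac12[[\Delta,X],X]
&=\sum[B_i,v_j]\nabla^2_{ij}+\sum v_jB_i\,T_{\cR(b_i\times b_j)}\\
&=X^2-\sum\nabla^2_{ii}-\sum V_{b_k}T_{\cR b_k}.
\end{align*}
Apply this to $u$, pair with $u$, and substitute $V=T-S$.
\end{proof}

Put $a_k=\|X_+u_k\|^2$ and $b_k=\|X_-u_k\|^2$. Since
$[\Delta,X]u_k=2(k+1)X_+u_k-2kX_-u_k$, the lemma gives
\begin{equation}\label{local}
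(2k+3)a_k-(2k-1)b_k=\cE(u_k)-\cT(u_k).
\end{equation}

\begin{Lemma}\label{weights}
{\rm (1)} Every function $f$ on $SM$ with $f,\nabla f\in L^2$ satisfies
\[
\sum_{k\le K}\|\nabla f_k\|^2\le CK\|Xf\|\,\|\nabla f\|,\qquad K\ge1 .
\]
{\rm (2)} Every smooth section $u$ satisfies
\[
\sum_{2N\le k\le4N}\cE(u_k)\le CN\sum_{k\ge N}\frac{\|u_k\|^2}{k}
+CN\|Pu\|\,\|\nabla u\|,\qquad N\ge2 .
\]
\end{Lemma}

\begin{proof}
For $k\ge1$ let $z_k$ be $\cE(u_k)$ minus the right-hand side of (\ref{grad}), so
that $z_k\ge\|\cR^{1/2}Tu_k\|^2$. Put $\alpha_k=2k+1-\frac1k$ and
$\beta_k=2k+1-\frac1{k+1}$. By (\ref{local}) and (\ref{twist}),
\begin{equation}\label{ab}
\beta_ka_k-\alpha_kb_k=z_k-\cT(u_k)\ge\tfrac12z_k-C\|u_k\|^2 .
\end{equation}
In particular
\begin{equation}\label{Ek}
\cE(u_k)\le C(a_k+z_k+\|u_k\|^2).
\end{equation}
When $s=0$ the terms $\|u_k\|^2$ can be omitted from (\ref{ab}) and (\ref{Ek}).

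Since $\beta_k/\alpha_k=1+O(k^{-3})$, there are positive numbers
$\kappa_j=1+O(j^{-2})$ with $\kappa_{k+1}=\kappa_{k-1}\beta_k/\alpha_k$. Let
$D=X_+-X_-$. Then $\Rea\langle(Xu)_j,(Du)_j\rangle=a_{j-1}-b_{j+1}$, where
$a_{-1}=0$. For a bounded sequence $\tau_j$ with $\tau_{-1}=0$ we obtain from
(\ref{ab})
\begin{multline}\label{sum}
\sum_{k\ge0}\kappa_{k+1}(\tau_{k+1}-\tau_{k-1})a_k
+\sum_{k\ge1}\frac{\tau_{k-1}\kappa_{k-1}}{\alpha_k}\bigl(z_k-\cT(u_k)\bigr)\\
=\sum_{j\ge0}\tau_j\kappa_j\Rea\langle(Xu)_j,(Du)_j\rangle .
\end{multline}

For (1) we may assume that $f$ is smooth. Take $s=0$ and $\tau_j=\min(j+1,K+2)$.
The left-hand side of (\ref{sum}) is at least $c\sum_{k\le K}\|\nabla f_k\|^2$, and
the right-hand side is at most $CK\|Xf\|\,\|\nabla f\|$.

For (2) take $\tau_j=0$ for $j\le N$ and $\tau_j=1-N/j$ for $j>N$. Then
$\tau_{k+1}-\tau_{k-1}\ge cN/k^2$ for $k\ge N$. On the right of (\ref{sum}) write
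$Xu=Pu+i\la u$. The first summand contributes at most $C\|Pu\|\,\|\nabla u\|$.
With $q_j=\Rea\langle i\la u_j,X_+u_{j-1}\rangle$, the second contributes
\[
\sum_j\tau_j\kappa_j(q_j-q_{j+1})
=\sum_{j>N}(\tau_j\kappa_j-\tau_{j-1}\kappa_{j-1})q_j
\le C\sum_{j>N}\frac N{j^2}\|u_j\|\,a_{j-1}^{1/2}.
\]
We absorb the factors $a_{j-1}^{1/2}$ in the left-hand side and use (\ref{ab}).
This gives
\[
\sum_{k\ge N}\Bigl(\frac N{k^2}\,a_k+\frac{\tau_{k-1}}{k}\,z_k\Bigr)
\le C\sum_{k\ge N}\frac{\|u_k\|^2}{k}+C\|Pu\|\,\|\nabla u\| ,
\]
and (2) follows from (\ref{Ek}).
\end{proof}

Now let $W$ be as in Theorem B. Rotation of the frame about $e_1$ commutes with
$\Phi$, so we may assume that rotation by an angle $t$ multiplies $W$ by $e^{ist}$.
After complex conjugation we may assume $s\ge0$. With $\zeta=(e_2+ie_3)/\sqrt2$,
the formula
\[
w(x,e_1)=W(x,e_1,e_2,e_3)\,\zeta^{\otimes s}
\]
defines an $L^2$ section of $\pi^*E$. The derivative $\nabla_{e_i}w$ corresponds to
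$H_iW$, so $Pw=0$. Put
\begin{gather*}
m(N)=\sum_{k\ge N}\|w_k\|^2,\qquad
\varepsilon_N=\frac1{N^2}\Bigl(1+\sum_{k\le N}k\,m(k)\Bigr),\\
y_N=w-e^{-\Delta/N^2}w .
\end{gather*}

\begin{Lemma}\label{energy}
We have $\cE(w)<\infty$ and $\cP(w)=0$. Moreover
\[
\cE(y_N)+\|y_N\|^2\le C\varepsilon_N,\qquad
\|Py_N\|^2\le\frac{C\varepsilon_N}{N^2},\qquad
\cP(y_N)\le\frac{C\varepsilon_N}{N}.
\]
\end{Lemma}

\begin{proof}
Apply Lemma \ref{weights}(2) to the sections $w^L$ of Theorem C and let
$L\to\infty$. By lower semicontinuity the inequality holds for $w$, without its
last term. Summing over $N,2N,4N,\dots$ gives
\begin{equation}\label{tail}
\sum_{k\ge2N}\cE(w_k)\le C\,m(N),\qquad N\ge2 .
\end{equation}
For $k\le3$ we use $X_+w^L_k=(Xw^L)_{k+1}-X_-w^L_{k+2}$. By (\ref{local}),
(\ref{twist}) and downward induction on $k$, the numbers $\cE(w^L_k)$ stay bounded.
Thus $\cE(w)<\infty$. Put $\omega_k=\min((k+1)^2/N^2,1)$. Summation by parts and
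(\ref{tail}) give
\begin{equation}\label{omega}
\sum_k\omega_k\bigl(\cE(w_k)+\|w_k\|^2\bigr)\le C\varepsilon_N .
\end{equation}

Let $y=\sum\chi_kw_k$ for a bounded real sequence $\chi_k$. Put
$\delta_j=\chi_j-\chi_{j-1}$, $A_j=X_+w_{j-1}$ and $C_j=X_-w_{j+1}$. Since
$A_j+C_j=i\la w_j$,
\begin{align*}
(Py)_j&=-\delta_jA_j+\delta_{j+1}C_j,\\
([\Delta,X]y)_j&=2j\chi_{j-1}A_j-2(j+1)\chi_{j+1}C_j .
\end{align*}
If $\chi$ has finite support, Lemma \ref{pestov} and density give
\begin{equation}\label{Py}
\cP(y)=\sum_j\Rea\langle(Py)_j,([\Delta,X]y)_j\rangle .
\end{equation}
We know that $\sum(\|A_j\|^2+\|C_j\|^2)<\infty$. Multiplying $\chi_k$ by a smooth
cutoff in $k/K$ and letting $K\to\infty$, we see by dominated convergence that
(\ref{Py}) holds whenever $j\delta_j$ is bounded. The choice $\chi\equiv1$ gives
$\cP(w)=0$.

For $y_N$ we have $\chi_k=1-e^{-k(k+1)/N^2}$. This sequence is nondecreasing and
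\[
\chi_j+j\delta_j\le C\omega_j,\qquad
\delta_j^2\le C\omega_j/N^2,\qquad
(j+1)|\delta_{j+1}-\delta_j|\le C/N .
\]
The first two estimates for $y_N$ now follow from (\ref{omega}). So does the
third, because the $j$th term of (\ref{Py}) is at most
\[
-2j\chi_{j-1}\delta_j\|A_j-C_j\|^2+\frac{C\omega_j}{N}\bigl(\|A_j\|^2+\|C_j\|^2\bigr).
\qedhere
\]
\end{proof}

If $s=0$ and $\la=0$, the equation $\cP(w)=0$ gives $\nabla w=0$, and $w$ is
constant by Lemma \ref{access}. So $\phi$ is ergodic. In general $|w|$ is invariant
under $\phi$, and from now on we may assume that $|w|=1$ almost everywhere.

A jump of $w$ along a curve in each sphere $S_xM$ would make $m(N)$ of order
$1/N$. The next lemma excludes this.

\begin{Lemma}\label{decay}
We have $Nm(N)\to0$, and hence $N\varepsilon_N\to0$.
\end{Lemma}

\begin{proof}
Suppose not. Then there is a sequence $N\to\infty$ along which $Nm(N)\ge c$ and
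$k\,m(k)\le CNm(N)$ for all $k\le N$. (If $k\,m(k)$ is unbounded, take its
successive records.) Along this sequence $\varepsilon_N\le Cm(N)\le C\|y_N\|^2$.
Also $|y_N|\le2$ pointwise. By Lemma \ref{energy}, the sections
$u^N=y_N/\|y_N\|$ satisfy
\begin{equation}\label{uN}
\cE(u^N)\le C,\quad \|Pu^N\|\le\frac CN,\quad \cP(u^N)\le\frac CN,\quad
|u^N|\le C\sqrt N .
\end{equation}
Each fixed Fourier mode of $u^N$ is $O(N^{-3/2})$, so $u^N\to0$ weakly. After
passing to a subsequence, the densities $f^N=|u^N|^2$ converge weakly to a
probability measure $\nu$ on $SM$. It is invariant under $\phi$, since
$Xf^N=2\Rea\langle Pu^N,u^N\rangle_{E}$.

For $v\in S_xM$ let $\fr(v)\subset T_xM$ be the span of the images of $\cR$ at all
points of the geodesic of $v$, brought to $x$ by parallel transport.

\smallskip
{\it Step 1: $\dim\fr(v)\le1$ on the support of $\nu$.}
After passing to a further subsequence, $u^N$ has a microlocal defect measure
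$\hat\nu$ \cite{Ge}. This is a measure on the cosphere bundle of $SM$ which projects
to $\nu$, and $\langle Gu^N,u^N\rangle\to\int g\,d\hat\nu$ for every classical
pseudodifferential operator $G$ of order zero with scalar principal symbol $g$.

The sequences $\nabla u^N$ and $\cR^{1/2}Vu^N$ are bounded in $L^2$, so $\hat\nu$ is
supported where the symbols of these operators vanish. At such a covector the
horizontal part is zero, and the normalized vertical part $Y$ satisfies
$\cR(v\times Y)=0$. We identify the covector with the frame $(v,Y,v\times Y)$. Then
$\hat\nu$ is a measure on $FM$, and $\cR e_3=0$ on its support $\Sigma$.

Extend $g\in C^\infty(FM)$ to a symbol that, near these covectors, depends only on
$v$ and on the direction of the vertical part. Let $b$ be a vector field on $M$,
with horizontal lift $b^H$ to $FM$. Parallel transport maps the spheres $S_xM$
isometrically to each other. Hence the principal symbol of $[\nabla_b,G]$ restricts
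to $b^Hg$ on $FM$. Since $\nabla_bu^N$ is bounded, integration by parts gives
\[
|\langle[\nabla_b,G]u^N,u^N\rangle|\le C(\|Gu^N\|+\|G^*u^N\|),
\]
and in the limit
\begin{equation}\label{fisher}
\Bigl|\int b^Hg\,d\hat\nu\Bigr|\le C\|g\|_{L^2(\hat\nu)} .
\end{equation}
Write $X=\sum v_i\nabla_i$ locally. The symbols of the $\nabla_i$ vanish on $FM$, so
the symbol of $[P,G]$ restricts there to $H_1g$. As $Pu^N\to0$, the measure
$\hat\nu$ is invariant under $\Phi$.

Let $I$ be the ideal of smooth real functions vanishing on $\Sigma$. It is
invariant under $\Phi$. If $g\in I$, then (\ref{fisher}) applied to all multiples
of $g$ shows that $b^Hg\in I$. So $I$ is stable under horizontal derivatives.

For a frame $z\in\Sigma$ over $x$, identify vertical vectors at $z$ with axes of
rotation in $T_xM$. Let ${\mathfrak a}_z\subset T_xM$ be the space of vertical gradients
at $z$ of the elements of $I$. It has three properties.

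First, ${\mathfrak a}_z$ is orthogonal to the image of $\cR$. Indeed, $I$ is stable
under brackets of horizontal fields, and their vertical parts span this image.

Second, $\mathfrak a$ is parallel along the orbit of $z$. To see this, let $U$
generate the rotation about one of the vectors of the frame, and let $g\in I$.
The field $[H_1,U]$ is horizontal, so
\[
\frac d{dt}\bigl(U(g\circ\Phi_{-t})\bigr)(\Phi_tz)
=\bigl([H_1,U](g\circ\Phi_{-t})\bigr)(\Phi_tz)=0 .
\]

Third, ${\mathfrak a}_z$ contains $e_3\times\cR b$ for every $b$, since this is the
vertical gradient of $\langle\cR e_3,b\rangle\in I$.

It follows that $e_3\times\fr(e_1)$ is orthogonal to $\fr(e_1)$. We also have
$\fr(e_1)\subset e_3^\perp$, and on this plane $e_3\times$ is a rotation by $\pi/2$.
So $\fr(e_1)$ is not the whole plane.

\smallskip
{\it Step 2: the set ${\mathcal A}=\{(x,v):\operatorname{im}\cR_x=\re v\}$ is
$\nu$-null.}
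By (\ref{uN}) we have $\|Xf^N\|\le CN^{-1/2}$ and $\|\nabla f^N\|\le CN^{1/2}$. Lemmas
\ref{weights}(1) and \ref{access}(1) give $\sum_{k\le2K}\|f^N_k\|^2\le CK$. Hence the
Fourier modes of $\nu$ belong to $L^2$ and
\[
\sum_{k\le2K}\|\nu_k\|^2\le CK .
\]
Let $F_K=(K+1)^{-2}\sum_{k\le K}(2k+1)P_k$, where the $P_k$ are the Legendre
polynomials. Where $\operatorname{im}\cR_x$ is spanned by a unit vector $e$, put
\[
g(x,v)=F_K(\langle e,v\rangle)^2+F_K(-\langle e,v\rangle)^2,
\]
and put $g=0$ elsewhere. This Borel function has degree at most $2K$ in $v$. It
satisfies $0\le g\le2$ and $\int g\le CK^{-2}$, and $g\ge1$ on $\mathcal A$. Thus
$\nu({\mathcal A})\le C\sqrt K\,\|g\|\le CK^{-1/2}$ for all $K$.

\smallskip
{\it Step 3: $\cT(u^N)\to0$ along a subsequence.}
We may assume that $\nabla u^N\otimes\overline{u^N}$ and
$\cR^{1/2}Tu^N\otimes\overline{u^N}$ converge weakly as measures with values in
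$\pi^*(TM\otimes\operatorname{End}E)$. By the Cauchy--Schwarz inequality the limits
are $p\,\nu$ and $q\,\nu$ with $p,q\in L^2(\nu)$. Put $\eta=\cR^{1/2}q$. Then
\begin{equation}\label{limT}
\cT(u^N)\to\int\Rea\sum_i\operatorname{tr}(S_i^*\eta_i)\,d\nu .
\end{equation}
By (\ref{ricci}), $P\nabla u-\nabla Pu=(\cR Tu)\times v$. Hence
\begin{align*}
X(\nabla u\otimes\bar u)={}&((\cR Tu)\times v)\otimes\bar u
+\nabla(Pu\otimes\bar u)\\
&-Pu\otimes\overline{\nabla u}+\nabla u\otimes\overline{Pu}.
\end{align*}
By density this holds in the sense of distributions for $u=u^N$. In the limit
$X(p\,\nu)=(\eta\times v)\,\nu$. Since $\nu$ is invariant, for $\nu$-almost every $v$
\begin{equation}\label{ode}
p(\phi_1v)-p(v)=\int_0^1(\eta\times v)\circ\phi_t\,dt ,
\end{equation}
where the fibres along the geodesic are identified by parallel transport.

The integrand in (\ref{limT}) vanishes where $\cR=0$. By Steps 1 and 2, we need
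only consider the invariant set where $\fr(v)=\re e$ for a unit vector $e\ne\pm v$.
There $e$ is parallel along the geodesic and $\eta=e\otimes\eta_e$. The integrand
is $\Rea\operatorname{tr}(S_e^*\eta_e)$. Put
\[
\psi(v)=|e\times v|^{-2}\Rea\operatorname{tr}(S_e^*\,p_{e\times v}),
\]
which does not depend on the sign of $e$. By (\ref{ode}),
\[
\psi\circ\phi_1-\psi=\int_0^1\Rea\operatorname{tr}(S_e^*\eta_e)\circ\phi_t\,dt .
\]
On the invariant subset where $|e\times v|\ge\delta$ the function $\psi$ is
integrable, so this subset contributes zero to (\ref{limT}). Now let $\delta\to0$.

\smallskip
We can now finish. Step 3 and (\ref{uN}) give $\|\nabla^\perp u^N\|\to0$. Together
with $X\nu=0$ this shows that $\nabla\nu=0$. By Lemma \ref{access}(1) each $\nu_k$ is
constant, so $\nu$ is the normalized Liouville measure. By Step 1,
$\dim\fr(v)\le1$ for all $v$. Thus every geodesic $\gamma$ has a parallel unit
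normal field $n$ with $\cR n=0$, and $n\times\dot\gamma$ is a parallel Jacobi field.
This contradicts the assumption that $M$ has rank one.
\end{proof}

\begin{Lemma}\label{winding}
We have $\cT(w)=0$.
\end{Lemma}

\begin{proof}
By Lemmas \ref{energy} and \ref{decay} there is a sequence $N\to\infty$ such that,
for almost every $x$, we have $\cR^{1/2}Tw\in L^2(S_xM)$ and
\begin{equation}\label{fibre}
N\int_{S_xM}\bigl(|y_N|^2+|\cR^{1/2}Ty_N|^2\bigr)\to0 .
\end{equation}
Fix such an $x$, and a unit eigenvector $e$ of $\cR_x$ with positive eigenvalue.
It suffices to prove that $\int_{S_xM}\Rea\langle T_ew,S_ew\rangle_E=0$.

Take spherical coordinates $(\theta,\varphi)$ with $\cos\theta=\langle e,v\rangle$. Let
$e_2,e_3$ be the unit coordinate vectors. Away from the poles they define a
section $\zeta^{\otimes s}$, for which
\[
T_e\zeta^{\otimes s}=0,\qquad
\langle S_e\zeta^{\otimes s},\zeta^{\otimes s}\rangle_E=-is\cos\theta .
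\]
Write $w=h\,\zeta^{\otimes s}$. Then $|h|=1$ and
$T_ew=-(\partial_\varphi h)\,\zeta^{\otimes s}$. For almost every $\theta$ the loop
$h(\theta,\cdot)$ is of class $H^1$. Let $d(\theta)$ be its winding number. Then
\begin{equation}\label{wind}
\int_{S_xM}\Rea\langle T_ew,S_ew\rangle_E
=2\pi s\int_0^\pi d(\theta)\cos\theta\sin\theta\,d\theta .
\end{equation}

We claim that $d$ is constant almost everywhere. Fix a band
$\delta\le\theta\le\pi-\delta$, and put
$h_N=\langle e^{-\Delta/N^2}w,\zeta^{\otimes s}\rangle_E$. By the gradient bound for
the heat semigroup, $h_N$ is Lipschitz on the band with constant $CN$. Also
$|h-h_N|\le|y_N|$ and $|\partial_\varphi(h-h_N)|\le|T_ey_N|$. By (\ref{fibre}) and the
Sobolev inequality on the circle,
\[
\sup_\varphi|h-h_N|\le1/4
\]
for all $\theta$ in the band outside a set of measure $o(1/N)$. The Lipschitz bound
then gives $|h_N|\ge1/2$ on the whole band when $N$ is large. So $h_N$ has the same
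winding number on all circles of latitude in the band, and this number equals
$d(\theta)$ outside the exceptional set. Letting $N\to\infty$ and then $\delta\to0$
proves the claim. Hence (\ref{wind}) vanishes.
\end{proof}

We can now complete the proof of Theorem B. Lemmas \ref{energy} and \ref{winding}
give $\nabla^\perp w=0$. Thus $H_1W=i\la W$ and $H_2W=H_3W=0$, and $W$ is smooth by
Lemma \ref{access}(2). On a fibre of $FM$ it is a continuous map $SO(3)\to S^1$
with winding number $s$ along the rotations about $e_1$. Since $\pi_1(SO(3))$ is
finite, $s=0$.

So $w$ is a smooth function on $SM$. Let $\vartheta$ be the canonical contact form.
The $1$-form $dw/(iw)-\la\vartheta$ is invariant under $\phi$ and vanishes on
horizontal vectors. The Jacobi fields that it determines are therefore parallel,
and the form is zero on the open set of vectors of rank one. Differentiating, we
get $\la\,d\vartheta=0$ on that set. Hence $\la=0$ and $\nabla w=0$, and $w$ is
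constant. \qed

\section{Proof of Theorem C}

Again $P=X-i\la$. We use the symbol classes $S^m=S^m_{1,0}$ on $T^*SM$ and the
corresponding operator classes $\Psi^m$ \cite[Section 18.1]{H}. Fix a quantization
$\Op$ on $\pi^*E$ that sends $1$ to the identity and real scalar symbols to
symmetric operators. A dot denotes the derivative along the lift of $\phi$ to
$T^*SM$, so that $[P,\Op(a)]$ has principal symbol $\dot a$.

With $\sigma$ and $Y$ as in Section 2, put
\[
\rho^2=\sigma^2+\int_0^1|Y|^2\,dt,\qquad
Q=\int_0^1\bigl(|Y'|^2-\langle R(Y,\dot\gamma)\dot\gamma,Y\rangle\bigr)\,dt .
\]
Then $\rho^2$ is a smooth positive definite quadratic form on $T^*SM$. Its first
derivative is $2\int_0^1\langle Y,Y'\rangle\,dt$ and its second derivative is $2Q$.
As the curvature is nonpositive,
$|Y''|^2\le-C\langle R(Y,\dot\gamma)\dot\gamma,Y\rangle$. Hence
\begin{equation}\label{Q}
(\rho\dot\rho)^2\le\rho^2Q,\qquad |Y'(0)|^2\le CQ .
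\end{equation}
For $L\ge1$ put $r=(L^2+\rho^2)^{1/2}$. Then
\begin{equation}\label{convex}
\ddot r=\frac Qr-\frac{(\rho\dot\rho)^2}{r^3}\ge\frac{L^2Q}{r^3}.
\end{equation}

\begin{Lemma}\label{virial}
Let $A_L$, $L\ge1$, be a bounded family in $\Psi^{1/2}$, acting from $\pi^*E$ to a
Hermitian bundle, whose principal symbols satisfy $|a_L|^2\le C\ddot r$. If
$w\in L^2$ and $Pw$ is smooth, then
\[
\|A_Lw\|^2\le C\|w\|^2+CL^{-1}\|Pw\|_{H^2}\|w\| ,
\]
with $C$ independent of $L$ and $w$.
\end{Lemma}

\begin{proof}
For $p\ge1$ define
\[
z=\frac{\dot r}{(p^2+r)^{1/2}},\qquad \epsilon=\frac p{(p^2+r)^{1/2}}\le1 .
\]
Here $\dot r$ is a fixed quadratic form divided by $r$. A derivative
$\partial_x^\beta\partial_\xi^\alpha$ of a power of $r$, or of $p^2+r$, is bounded by
$C\langle\xi\rangle^{-|\alpha|}$ times that power. So, uniformly in $p$ and $L$,
\[
z\in S^{1/2},\qquad pz\in S^1,\qquad Lpz\in S^2,\qquad \epsilon^{1/2}\in S^0 .
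\]
All bounds below are uniform in $p$ and $L$. Put
\[
Z=\Op(z),\qquad G=p[P,Z],\qquad A'=A_L\Op(\epsilon^{1/2}).
\]
The operator $G\in\Psi^1$ is symmetric, with principal symbol
$p\dot z=\epsilon\ddot r-\frac12\epsilon z^2$. The sharp G\aa rding inequality says that
a symmetric operator of order one with nonnegative principal symbol is bounded
below. Therefore
\begin{equation}\label{garding}
G+Z^2\ge c\,A'^*A'-C .
\end{equation}
The double commutator $[Z,[Z,G]]$ has order $\frac12+\frac12+1-2=0$, so it is
bounded on $L^2$.

Since $Z$ is symmetric of order $1/2$, it is essentially self-adjoint. By the usual
energy estimates, $e^{itZ}$ preserves each Sobolev space, with norm growing at most
polynomially in $t$. Let $B=(1+Z^2)^{-1/2}$. We claim that on smooth sections
\begin{equation}\label{comm}
p[P,\arctan Z]=BGB+O(1),
\end{equation}
where $O(1)$ denotes an operator bounded on $L^2$. Indeed,
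$(1+x^2)^{-1}=\frac12\int e^{-|t|}e^{itx}\,dt$, and Duhamel's formula gives
\[
p[P,\arctan Z]=\frac12\int_{\re}e^{-|t|}\int_0^1
e^{i\tau tZ}Ge^{i(1-\tau)tZ}\,d\tau\,dt .
\]
The second $\tau$-derivative of the inner integrand has norm $t^2\|[Z,[Z,G]]\|$. By
the trapezoidal rule, the right-hand side equals
\[
\tfrac12(B^2G+GB^2)+O(1)=BGB+\tfrac12[B,[B,G]]+O(1).
\]
The Fourier transform of $(1+x^2)^{-1/2}$ is integrable against every polynomial,
and
\[
\|[e^{itZ},[e^{it'Z},G]]\|\le|tt'|\,\|[Z,[Z,G]]\| .
\]
So $[B,[B,G]]=O(1)$, which proves (\ref{comm}).

Since $BZ^2B\le1$ and $P$ is skew-symmetric, (\ref{garding}) and (\ref{comm}) give
\[
c\|A'Bu\|^2\le C\|u\|^2+2\|p\arctan(Z)Pu\|\,\|u\|
\]
for smooth $u$. By Friedrichs' lemma there are smooth $u\to w$ with $Pu\to Pw$ in
$L^2$. For fixed $p$ the operator $p\arctan Z$ is bounded, so the inequality holds
for $w$. Moreover
\[
\|p\arctan(Z)Pw\|\le\|pZPw\|\le CL^{-1}\|Pw\|_{H^2}.
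\]
Finally let $p\to\infty$ with $L$ fixed. Then $Zu\to0$ for smooth $u$, so $B$ tends
strongly to the identity, and so does $\Op(\epsilon^{1/2})$. Thus $A'Bw\to A_Lw$ as
distributions, and the lemma follows by lower semicontinuity.
\end{proof}

Suppose now that $Pw=0$, and that $A_Lu\to0$ in $L^2$ for each smooth $u$. Applying
the lemma to $w-u$ gives $\limsup\|A_Lw\|\le C\|w-u\|$. Since $u$ is arbitrary,
$A_Lw\to0$.

Choose a real function $\chi\in C_c^\infty(\re)$ equal to $1$ near $0$. Put
$\chi_L=\chi(\rho^2/L^2)$ and $w^L=\Op(\chi_L)w$. These sections are smooth and
converge to $w$ in $L^2$. Consider the two families
\[
L^{1/2}[P,\Op(\chi_L)]\qquad\text{and}\qquad L^{-1/2}\nabla^\perp\Op(\chi_L).
\]
The symbols $L^{1/2}(\chi_L-1)$ are bounded in $S^{1/2}$ and tend to zero in $S^1$.
The symbols $L^{-1/2}\chi_L$ are bounded in $S^{-1/2}$ and tend to zero in $S^0$. So
both families are bounded in $\Psi^{1/2}$ and tend to zero on smooth sections.
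Their principal symbols are supported where $r\le CL$, and by (\ref{Q}) have
squared norm at most $CQ/L$. By (\ref{convex}), Lemma \ref{virial} applies to both.
We conclude that
\[
L^{1/2}\|Pw^L\|\to0,\qquad L^{-1/2}\|\nabla^\perp w^L\|\to0 .
\]
Since $Xw^L=Pw^L+i\la w^L$ is bounded in $L^2$, Theorem C follows. \qed

\begin{Remark}{\rm
The proof of Theorem C does not use the dimension. The proof of Theorem B uses
it in three essential places. The estimate (\ref{twist}) needs a nonpositive
curvature operator. Steps 1 and 3 of Lemma \ref{decay} reduce the curvature along
a geodesic to a single axis. Lemma \ref{winding} uses that the structure group of
$FM\to SM$ is a circle. We do not obtain an analogue of Theorem A in higher odd
dimensions.}
\end{Remark}

\end{document}
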